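\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\Sha}{\mathrm{Sha}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title{Defining the integers in rings of functions, and Hilbert's tenth problem for function fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Moret-Bailly and Shlapentokh proved that Hilbert's tenth problem is undecidable over every holomorphy ring $R\neq K$ of a one-variable function field $K/C$ of characteristic zero. We strengthen this in two ways. First, $\Z$ is Diophantine in every such ring, and more generally in every $C$-subalgebra of a finitely generated extension of $C$ that is not a field. Any one nonzero nonunit suffices as a parameter. Second, undecidability also holds for $R=K$ as soon as $C$ has a finite extension of degree divisible by $4$. This covers $\Q^{\rm ab}(t)$, $\Q^{\rm solv}(t)$, and all function fields of transcendence degree at least two over any field of characteristic zero.
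\end{abstract}

\maketitle

\section{Introduction}

All fields have characteristic zero. A subset of $R^n$ is \emph{Diophantine with coefficients in} a subring $R_0\subset R$ if it is defined by a positive existential formula with coefficients in $R_0$. We say that \emph{H10 is undecidable over $R$} if, for some finitely generated subring $R_0$, no algorithm decides whether a finite system of polynomial equations over $R_0$ has a solution in $R$.

\subsection*{Previous results}
Let $K$ be a one-variable function field with constant field $C$. Moret-Bailly and Shlapentokh \cite[Theorems 1 and 2]{MS} proved that H10 is undecidable over every holomorphy ring $R\ne K$. This leaves two questions.

\emph{Is $\Z$ Diophantine in $R$?} This is known for rings of $S$-integers with $S$ finite \cite{De78,Sh,MiS}. By \cite[Theorem 3]{MS}, it holds for all $R\neq K$ under the hypothesis that some set between $\Z$ and $C$ is Diophantine in $K$. The hypothesis holds when $C$ is large (ample), and in some related cases \cite{Ko}. For $\Q(t)$ it was obtained conditionally in \cite{GP}, and it follows by specialization from the recent Diophantine definition of $\Z$ in $\Q$ \cite{BB}. We know of no previous result for arbitrary $C$.

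\emph{Is H10 undecidable over $K$ itself?} The main known cases are the following.
\begin{itemize}
\item $K$ is formally real, or $C$ is a subfield of a $p$-adic field with $p$ odd \cite{De78,KR95,MB,Ei07}.
\item $K$ is a function field in at least two variables over an algebraically closed field \cite{KR92,Ei04}. Demeyer \cite{Dem} extended this to valued fields $C$ satisfying conditions on the value group and on $2$-cohomological dimensions.
\item $C$ is \emph{large} and has a finite extension of degree divisible by $4$ (Becher, Daans and Dittmann \cite{BDD}).
\item $C$ has a \emph{large} subfield whose algebraic closure is not contained in $C(\sqrt{-1})$ (Daans \cite[Theorem II]{Da}).
\end{itemize}
In the November 2026 version of \cite{Da}, Daans asks whether largeness can be dispensed with, and notes that this is open already for $K=C(t)$.

\subsection*{New results}
We answer the first question completely, in any dimension.

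\begin{mainthm}\label{A}
Let $K/C$ be a finitely generated field extension and $R\subset K$ a $C$-subalgebra. Let $t\in R$ be any nonzero nonunit. Then $\Z$ is Diophantine in $R$ with coefficients in $\Z[t]$. In particular, H10 is undecidable over $R$ with coefficients in $\Z[t]$.
\end{mainthm}

This contains Theorems 1--3 of \cite{MS} and removes the hypothesis of the third. On the second question, we remove largeness from the undecidability theorem of \cite{BDD} in characteristic zero.

\begin{mainthm}\label{B}
Suppose that $C$ has a finite extension of degree divisible by $4$. Then H10 is undecidable over every one-variable function field $K$ over $C$.
\end{mainthm}

The hypothesis holds for every Hilbertian field and for every field with a discrete valuation. It also holds for every solvable Galois extension of a number field, such as $\Q^{\rm ab}$ or $\Q^{\rm solv}$, because these have $A_5$-extensions. A function field in $n\geq2$ variables over $C$ is a one-variable function field over $C(t_1,\dots,t_{n-1})$. Hence the two theorems give the following.

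\begin{corollary}
Let $R$ be a domain containing a field $C$, whose fraction field $K$ is finitely generated and transcendental over $C$. Then H10 is undecidable over $R$, except possibly when $R=K$, $\operatorname{trdeg}(K/C)=1$, and no finite extension of $C$ has degree divisible by $4$.
\end{corollary}

We do not settle the exceptional case, which includes $\mathbb C(t)$. Both theorems use the following result.

\begin{mainthm}\label{C}
For every finitely generated extension $K/C$ there is a positive existential formula $\Phi(c)$, with coefficients in $\Z$, such that $\Phi(\Q)=\Q$ and every element of $\Phi(K)$ is algebraic over $C$. In transcendence degree one, $\Phi$ depends only on an upper bound for the genus.
\end{mainthm}

One cannot in general define $C$ itself. If $C=\Q(s_1,s_2,\dots)$ and $K=C(t)$, then for large $n$ the automorphism $s_n\mapsto s_n+t$ fixes any given finite set of parameters but does not preserve $C$.

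\subsection*{Methods and credit}
For Theorem \ref{C} we control parities of valuations by rational points on quadratic twists. This idea comes from the work of OpenAI \cite{OAI} on H10 over $\Q$. Bhargava and Burungale \cite{BB} also use pairs of twists and progressions of primes, and Proposition \ref{pair} is an analogue of their Theorem 2.3 for a different curve. We prove it from published results, adjusting Selmer groups by auxiliary primes in the manner of Swinnerton-Dyer and of Mazur and Rubin. Theorem \ref{A} combines Theorem \ref{C} with Denef's idea \cite{De78} of reducing at an additive fibre.

For Theorem \ref{B} we do not define a valuation. As in the work of Kim and Roush, a conic detects the parity of an order of vanishing. The main new point is that, for a CM endomorphism $\pi$ of prime degree $p\equiv3\pmod 4$, an explicit norm identity certifies the relation $Q'=\pm\pi Q$ between constant points. The certificate is reliable only if a certain constant is a nonsquare. We run it on many twists at once, so that it is reliable on at least one of them.

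\subsection*{Results used}
Besides standard facts on elliptic curves \cite{Si} and the Davis--Putnam--Robinson--Matiyasevich (DPRM) theorem, we use the following.
\begin{enumerate}
\item[(R1)] \cite{BCST} Let $E/\Q$ have CM, and suppose that the different of the CM field exactly divides the conductor of its Hecke character. Let $p$ be any prime of good ordinary reduction, $p=2$ included. If $\mathrm{Sel}_{p^\infty}(E/\Q)$ has corank one, then $E(\Q)$ is infinite.
\item[(R2)] \cite[Theorem 1.2]{GT} A set of primes of positive relative upper density contains arbitrarily long arithmetic progressions.
\item[(R3)] \cite{ABHS,KP} $\Z$ is Diophantine in the ring of integers of every number field. The quadratic case is due to Denef \cite{De75}.
\item[(R4)] Vinogradov's theorem in progressions \cite{Ay}: every sufficiently large integer congruent to $9$ modulo $12$ is a sum of three primes congruent to $7$ modulo $12$.
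\item[(R5)] \cite[Theorem 1.8(ii), with $\Gamma=E$]{MB} Let $B/C$ be a smooth projective geometrically connected curve, and let $f\in C[T]$ be a separable cubic with $f(0)\ne0$. Let $h\colon B\to\mathbb P^1$ be nonconstant, with all ramification indices at most $2$, and \'etale above $\infty$ and the roots of $T^4f(1/T)$. Then for infinitely many $\lambda\in\Z$, with $u=1/(\lambda h)$, the elliptic curve $f(u)y^2=f(x)$ has the same points over $C(B)$ as over $C(u)$. Complex multiplication is allowed.
\end{enumerate}

In formulas, ``$z\neq0$'' abbreviates $\exists z'\,(zz'=1)$. All our formulas are thus positive existential, so they remain true on passing to a larger ring.

\section{Points on pairs of twists}

For $d\neq 0$ consider the $2$-isogenous curves
\[
E_d:\ y^2=x(x^2+21dx+112d^2),\qquad E'_d:\ y^2=x(x^2-42dx-7d^2).
\]
The curve $E_1$ is $X_0(49)$, which has CM by $\Q(\sqrt{-7})$, and $E_d$ is its twist by $d$. Define
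\begin{align*}
\mathsf T(a,d)&:\quad \exists x,y,z\ \bigl(adz\neq0\ \wedge\ x=az^2\ \wedge\ y^2=x(x^2+21dx+112d^2)\bigr),\\
\mathsf D(a,b)&:\quad \exists d\ \bigl(\mathsf T(a,d)\wedge\mathsf T(a,bd)\bigr).
\end{align*}
Over a field, these formulas force their arguments to be nonzero and depend only on their square classes.

\begin{lemma}\label{parity}
Let $v$ be a discrete valuation of a field $K$, trivial on $\Q$. If $\mathsf D(a,b)$ holds in $K$, then $v(a)$ and $v(b)$ are not both odd.
\end{lemma}

\begin{proof}
Suppose $\mathsf T(a,d)$ holds with $v(a)$ odd and $v(d)$ even. Then $v(x)$ is odd, so $v(x)\ne v(d)$. The quadratic factor then has even valuation $2\min(v(x),v(d))$, and $v(y^2)$ is odd, which is absurd. So if $v(a)$ is odd, both $v(d)$ and $v(bd)$ are odd, and $v(b)$ is even.
\end{proof}

Divide the primes $q\equiv3\pmod4$ other than $7$ into two sets:
\[
q\in\cP_+\ \text{ if }\ \Bigl(\frac{-7}{q}\Bigr)=1,\qquad\quad q\in\cP_-\ \text{ if }\ \Bigl(\frac{7}{q}\Bigr)=1 .
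\]
By quadratic reciprocity, primes in $\cP_+$ are squares modulo $7$.

\begin{proposition}\label{pair}
Let $a>1$ be a product of distinct primes in $\cP_+$. Let $b\equiv1\pmod4$ be positive, squarefree and prime to $14a$. Suppose that $a$ is a square modulo every prime factor of $b$ outside $\cP_+$. Then $\mathsf D(a,b)$ holds in $\Q$.
\end{proposition}

We first carry out descent by $2$-isogeny \cite[X.4]{Si}. Let $d\equiv1\pmod4$ be a squarefree integer prime to $7$, of either sign. The descent homomorphisms $\delta$ on $E_d$ and $\delta'$ on $E'_d$ send $(x,y)$ to the square class of $x$, except that $\delta(0,0)=7$ and $\delta'(0,0)=-7$.

For a place $v$ of $\Q$, let $L_v,L'_v\subset\Q_v^\times/\Q_v^{\times2}$ be the local images of $\delta,\delta'$. By local duality they are orthogonal complements for the Hilbert symbol. The Selmer groups $S(d),S'(d)\subset\Q^\times/\Q^{\times2}$ consist of the classes lying in every $L_v$, respectively every $L'_v$. Put
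\[
\tau(d)=\#\{q\in\cP_+:q\mid d\}-\#\{q\in\cP_-:q\mid d\}.
\]

\begin{lemma}\label{local}
The local images are as follows, where ``units'' means the classes of even valuation.
\[
\begin{array}{c|cccccc}
v&\infty&2&7&q\nmid14d&q\mid d,\ q\in\cP_+&q\mid d,\ q\in\cP_-\\ \hline
L_v&1&\text{units}&\langle7\rangle&\text{units}&\text{all}&1\\
L'_v&\text{all}&\langle5\rangle&\langle-7\rangle&\text{units}&1&\text{all}
\end{array}
\]
If $q\mid d$ and $q\equiv1\pmod4$, then $|L_q|=2$. Moreover,
\begin{equation}\label{GW}
\dim S(d)-\dim S'(d)=\tau(d).
\end{equation}
\end{lemma}

\begin{proof}
The quadratic factor of $E_d$ is positive definite, so $L_\infty=1$. At $7$ we have $7\in L_7$, $-7\in L'_7$ and $|L_7||L'_7|=4$. The case $q\nmid14d$ is that of good reduction at an odd prime.

At $2$ we may assume $d\in\{1,5\}$. The values of the cubics are
\[
\begin{array}{c|cccc}
\text{curve}&E_1&E_5&E'_1&E'_5\\ \hline
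x&-37&75&5&5\\
y^2&8^2\cdot(-407)&50^2\cdot489&8^2\cdot(-15)&20^2\cdot(-15)
\end{array}
\]
and these are squares in $\Q_2$. As $-37\equiv75\equiv3\pmod8$, we get $L_2\supset\langle3,7\rangle$ and $L'_2\supset\langle5\rangle$. Both inclusions are equalities because $|L_2||L'_2|=8$.

Let $q\mid d$ and $(x,y)\in E_d(\Q_q)$ with $x\neq0$. If $v_q(x)\le0$, the quadratic factor is a square, hence so is $x$. If $v_q(x)\geq2$, the quadratic factor has class $7$, hence so does $x$. If $v_q(x)=1$, then $x/d$ must be a root modulo $q$ of $T^2+21T+112$, which has discriminant $-7$. Thus $L_q=\langle7\rangle$ if $-7$ is a nonsquare modulo $q$. Otherwise $L_q=\langle7,d\alpha\rangle$, where $\alpha\in\Z_q^\times$ is a root; these classes are attained on $2$-torsion points. This gives the assertions for $q\mid d$.

Finally, the Greenberg--Wiles formula \cite[(8.7.9)]{NSW} for the module $\Z/2\Z$ reads
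\[
|S(d)|/|S'(d)|=\prod_v\bigl(|L_v|/2\bigr),
\]
which is \eqref{GW}.
\end{proof}

\begin{lemma}\label{point}
If $S(d)=\langle7,a\rangle$ has order $4$ and $S'(d)=\langle-7\rangle$, then $\mathsf T(a,d)$ holds in $\Q$.
\end{lemma}

\begin{proof}
Since $a\notin\langle7\rangle$, it suffices to show $a\in\delta(E_d(\Q))$. Suppose not. Then the images of $\delta$ and $\delta'$ on rational points both have order $2$. The product of these orders is $2^{\mathrm{rank}+2}$, so the rank is zero.

Let $\phi\colon E_d\to E'_d$ be the $2$-isogeny. The descent sequences give $\Sha(E_d)[\phi]=0$ and $\Sha(E'_d)[\hat\phi]\cong\Z/2\Z$. Hence $\Sha(E'_d)[2]\cong\Z/2\Z$. If $\Sha(E'_d)[2^\infty]$ were finite, Cassels' alternating pairing \cite[X.4.14]{Si} would force it to have even $2$-rank. So it is isomorphic to $\Q_2/\Z_2$. Thus the $2^\infty$-Selmer group of $E'_d$, and by isogeny that of $E_d$, has corank one.

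The curve $E_d$ has conductor $49d^2$, so $\sqrt{-7}$ exactly divides the conductor of its Hecke character. It has good ordinary reduction at $2$, since $2$ splits in $\Q(\sqrt{-7})$. By (R1) its rank is positive, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pair}]
The number of prime factors of $b$ in $\cP_+\cup\cP_-$ is even, so we can write $b=b_1b_2$ with $\tau(b_1)=\tau(b_2)$. For $i=1,2$ put $d_i=\pm ab_im$, with the sign that makes $d_i\equiv1\pmod4$. Here $m$ is a product, to be chosen, of distinct primes of $\cP_+\cup\cP_-$ not dividing $ab$, and $a$ will be a square modulo those in $\cP_-$.

For any such $m$ we have $d_1d_2\in b\,\Q^{\times2}$ and $\tau(d_1)=\tau(d_2)$. Also $\langle7,a\rangle\subset S(d_i)$, by Lemma \ref{local} and the hypotheses on $a$. By Lemma \ref{point} it suffices to arrange
\[
S(d_i)=\langle7,a\rangle,\qquad S'(d_i)=\langle-7\rangle\qquad(i=1,2).
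\]
We start with $m=1$ and enlarge it in three steps. By Dirichlet's theorem, every character of a finite subgroup of $\Q^\times/\Q^{\times2}$ equals $(\frac{\cdot}{r})$ for infinitely many primes $r$.

\emph{Step 1.} Let $\Sigma$ be the set of primes $q\mid b$ with $q\equiv1\pmod4$, and let $N=\langle-7,\Sigma\rangle$. For each $q\in\Sigma$, multiply $m$ by a new prime $r\in\cP_+$ modulo which $q$ is the only nonsquare in $\Sigma$. Since $L'_r=1$, from now on
\[
S'(d_i)\cap N=\langle-7\rangle .
\]

\emph{Step 2.} Let $V$ be generated by $-1$ and the primes dividing the current value of $14abm$. For each character $\chi$ of $V$ with $\chi(-1)=-1$ and $\chi(7)=\chi(a)=1$, multiply $m$ by a new prime inducing $\chi$. These primes lie in $\cP_-$.

An element of the new $S(d_i)$ is a square at each of these primes and has even valuation outside $14d_i$. So it lies in $V$ and is killed by all these $\chi$. Their common kernel is $\langle7,a\rangle$, because any two nonzero vectors of an $\mathbb F_2$-space are both sent to $1$ by some linear form. Hence $S(d_i)=\langle7,a\rangle$.

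\emph{Step 3.} By \eqref{GW}, $S'(d_1)$ and $S'(d_2)$ now have the same dimension. If it is $1$, we are done. Otherwise choose $c_i\in S'(d_i)\setminus N$. The group $\langle N,c_1,c_2\rangle$ maps into $\langle5\rangle\subset\Q_2^\times/\Q_2^{\times2}$, so it does not contain $-1$. We can therefore choose a new prime $r$ such that $(\frac\cdot r)$ is trivial on $N$ and equals $-1$ on each of $c_1,c_2,-1$. Then $r\in\cP_+$.

Multiply $m$ by $r$, so that $d_i$ becomes $-rd_i$. For $q\in\Sigma$ we have $(\frac{-r}q)=(\frac qr)=1$, so the local conditions at $q$ do not change. By Lemma \ref{local}, neither do those at any other place except $r$. Thus $S'(d_i)$ is replaced by the kernel of $(\frac\cdot r)$ on it, and its dimension drops by one. Since $\tau(d_i)$ rises by one, \eqref{GW} shows that $S(d_i)$ is still $\langle7,a\rangle$. Repeat until $\dim S'(d_i)=1$.
\end{proof}

\section{Proof of Theorem \ref{C}}

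\begin{proposition}\label{even}
For each $g\ge0$ there is a positive existential formula $\mathsf W(a)$ over $\Z$ with the following properties.
\begin{enumerate}
\item[(i)] If $K/C$ is a one-variable function field of genus at most $g$ and $\mathsf W(a)$ holds in $K$, then $a\neq0$ and $a$ has even order at every place of $K/C$.
\item[(ii)] $\mathsf W(p)$ holds in $\Q$ for a set of primes $p$ of positive relative density.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose elliptic curves $A_0,\dots,A_g$ over $\Q$, of positive rank and pairwise non-isogenous over $\overline\Q$. For instance, take the $j$-invariants to be reciprocals of distinct primes, so that the primes of potentially multiplicative reduction differ. Then twist each curve so that some non-torsion point with rational abscissa becomes rational. Write $A_j:\eta^2=f_j(\xi)$ with $f_j\in\Z[\xi]$ a monic cubic. Define
\[
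\mathsf W(a):\quad\bigwedge_{j=0}^g\ \exists\xi,\eta,r\ \Bigl(\eta^2=f_j(\xi)\ \wedge\ \mathsf D(a,11r)\ \wedge\ \bigvee_{\epsilon\mid42}\mathsf D(ar,\epsilon a\eta)\Bigr),
\]
where $\epsilon$ runs over the positive and negative divisors of $42$.

(i) At most $g$ of the $A_j$ are geometric isogeny factors of the Jacobian of $K$. So for some $j$ all points of $A_j(K)$ are constant. Take the witnesses for that $j$; then $\eta$ is a nonzero constant. If $v(a)$ were odd at a place $v$, Lemma \ref{parity} would make $v(r)$ even. Then $v(ar)$ and $v(\epsilon a\eta)$ would both be odd, contradicting the same lemma.

(ii) Let $p>11$ be a prime with $p\equiv11\pmod{28}$. All primes in this residue class lie in $\cP_+$. Fix $j$, and take a non-torsion point $Q\in A_j(\Q)$ in the formal group at $p$. With $z=-\xi/\eta$, we have $v_p(\eta)=-3v_p(z)$ on the formal group, and $v_p(z(pQ))=v_p(z(Q))+1$. So one of $Q$ and $pQ$ has $v_p(\eta)$ odd. Use that point.

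For a suitable $\epsilon\mid42$, the squarefree part $b$ of $\epsilon p\eta$ is positive, prime to $14p$, and congruent to $1$ modulo $4$. Choose a prime $r>p$ with $r\equiv p\pmod{28b}$. Then $r\in\cP_+$ and $pr\equiv p^2\pmod b$. Proposition \ref{pair} gives both $\mathsf D(p,11r)$ and $\mathsf D(pr,b)$.
\end{proof}

\begin{remark}
Section 2 and (R1) are used only for Proposition \ref{even}, and the preprint \cite{BB} gives a second, independent proof of it. By \cite[Lemma 2.2]{BB}, the equation
\[
(1-c)(x^4-c^2)(y^4-c^2)=z^2
\]
is solvable in $\Q$ if $c$ has square denominator, $0<c<1$, $v_2(c)\ge3$, and the squarefree part of $c$ is $7$ modulo $8$. Over $K$, solvability forces the poles of $c$ to have even order. Let $\mathsf W(a)$ require, for each $j$, a point $(\xi,\eta)\in A_j$ with $a\eta\neq0$ such that the equation is solvable both for $c=a/\eta^2$ and for $c=1/(a\eta^2)$. Then (i) follows as above. Property (ii) holds for $p\equiv7\pmod8$, on taking a rational point close to the origin at $2$, $p$ and $\infty$.
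\end{remark}

\begin{proof}[Proof of Theorem \ref{C}]
First let $K/C$ be a one-variable function field of genus at most $g$. Define
\[
\mathsf B(w):\quad\exists s\ \bigwedge_{i=0}^{2g+3}\mathsf W\bigl(s(w+i)\bigr).
\]
Suppose $\mathsf B(w)$ holds in $K$, with $w$ nonconstant of degree $n$. All quotients $(w+i)/(w+i')$ have even order everywhere. Hence all zeros of the $2g+4$ functions $w+i$ have even order, and in particular $n\ge2$. The Riemann--Hurwitz formula gives
\[
2g-2\ \geq\ -2n+(2g+4)\,n/2\ =\ gn\ \geq\ 2g,
\]
a contradiction. So $\mathsf B(K)$ consists of constants.

Let $n\geq0$ be an integer. By (R2) there is a progression $p+is$, $0\le i\le n+2g+3$, with $s>0$, all of whose terms satisfy $\mathsf W$ in $\Q$. Then $p/s$ and $p/s+n$ lie in $\mathsf B(\Q)$. So every integer is a difference of two elements of $\mathsf B(\Q)$, and we may take
\[
\Phi_g(c):\quad\exists w_1,\dots,w_4\ \Bigl(\bigwedge_{i=1}^4\mathsf B(w_i)\ \wedge\ w_3-w_4\neq0\ \wedge\ c\,(w_3-w_4)=w_1-w_2\Bigr).
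\]

In general, let $t_1,\dots,t_n$ be a transcendence basis of $K/C$; we may assume $n\geq1$. Let $C_i$ be the algebraic closure in $K$ of $C(t_j:j\ne i)$, and let $g$ bound the genera of all the $K/C_i$. Then $\Phi_g(K)\subset\bigcap_iC_i$. An element of this intersection is killed by every $\partial/\partial t_i$, so it is algebraic over $C$.
\end{proof}

\section{Proof of Theorem \ref{A}}

The elements of $R$ algebraic over $C$ form a field, and we replace $C$ by this field. Then $t$ is transcendental over $C$. The formula of Theorem \ref{C} satisfies $\Phi(\Q)\subset\Phi(R)\subset\Phi(K)\cap R$, so
\[
\Q\subset\Phi(R)\subset C.
\]

\emph{Step 1: a Diophantine set between $\Z$ and a finitely generated group.}
Consider the elliptic curve
\begin{equation}\label{cubic}
Y^2Z=X^3+tXZ^2-tZ^3
\end{equation}
with the point $P=(1:1:1)$. Its $j$-invariant $6912\,t/(4t+27)$ is transcendental over $C$. By the Lang--N\'eron theorem \cite{LN}, its group of $K$-points is finitely generated.

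Let $\cG$ be the smooth locus of \eqref{cubic} over $\Q[t]_{(t)}$. It is a group scheme \cite[IV.5.3]{Si2}. Its special fibre is the part $Y\neq0$ of the cuspidal cubic $Y^2Z=X^3$, which $X/Y$ identifies with the additive group. The point $P$ reduces to $1$.

Choose a maximal ideal $\mathfrak m$ of $R$ containing $t$. Then $R_{\mathfrak m}\subset K$ is a $\Q[t]_{(t)}$-algebra, and reduction gives a homomorphism
\[
\cG(R_{\mathfrak m})\longrightarrow(R/\mathfrak m,+).
\]
Its source is a subgroup of $\cG(K)$, so its image is finitely generated. Since $C$ embeds in $R/\mathfrak m$, the elements of $C$ whose residue lies in this image form a finitely generated group $\Gamma$.

Let $A$ be the set of $c\in\Phi(R)$ for which \eqref{cubic} has a solution in $R$ with
\[
X\in c+tR,\qquad Y\in1+tR.
\]
It is Diophantine with coefficients in $\Z[t]$. Such a solution defines a point of $\cG(R_{\mathfrak m})$ reducing to $c$, so $A\subset\Gamma$. For $n\in\Z$, the point $nP$ has homogeneous coordinates in $\Q[t]\subset R$ with $Y(0)=1$ and $X(0)=n$. Hence $\Z\subset A\subset\Gamma$.

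\emph{Step 2: a ring of integers.}
Let $r$ be the rank of $\Gamma$, and put $A'=\{c:\ c,c^2,\dots,c^r\in A\}$. This set contains $\Z$. If $c\in A'$, then $1,c,\dots,c^r$ are linearly dependent over $\Z$, so $c$ is algebraic over $\Q$.

The group generated by $A'$ is finitely generated, so it lies in a finite Galois extension $L_1\subset\overline K$ of $\Q$. Let $L$ be the number field $L_1\cap R$. Choose $M\ge1$ with $MA'\subset\cO_L$, and put $A''=MA'+\{0,\dots,M-1\}$. Then $\Z\subset A''\subset\cO_L$.

Let $\theta_1,\dots,\theta_m$ be a $\Z$-basis of $\cO_L$, and let $h\in\Z[T]$ be the product of their minimal polynomials. Every root of $h$ in $R$ is an algebraic integer in $L_1\cap R=L$. Therefore
\[
\cO_L=\Bigl\{\sum_{i=1}^m a_iz_i:\ a_i\in A'',\ z_i\in R,\ h(z_i)=0\Bigr\}
\]
is Diophantine in $R$ with coefficients in $\Z[t]$.

\emph{Step 3: the integers.}
By (R3), $\Z$ has a Diophantine definition in $\cO_L$. We can take its coefficients in $\Z$, as follows. Write the coefficients in the basis $(\theta_i)$. Replace the $\theta_i$ by existentially quantified variables, subject to the multiplication table of the basis and to the linear relation expressing $1$. Any solution of these conditions in $\cO_L$ is the image of $(\theta_i)$ under a ring endomorphism of $\cO_L$. Such an endomorphism is an automorphism and preserves $\Z$, so the new formula still defines $\Z$.

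Restricting all its variables to $\cO_L$ by Step 2, we obtain a definition of $\Z$ in $R$ with coefficients in $\Z[t]$. Undecidability follows from DPRM. \qed

\section{Proof of Theorem \ref{B}}

Let $\omega$ be a primitive cube root of unity, $F=\Q(\omega)$ and $\cO=\Z[\omega]$. Let $\Pi$ be the set of $\pi\in\cO$ whose norm is a prime congruent to $7$ modulo $12$. Every such rational prime is a product of two elements of $\Pi$.

\subsection{An undecidable problem with prime witnesses}

\begin{lemma}\label{poly}
There are a noncomputable set $H\subset\mathbb N$ and a polynomial $G\in\cO[N,Y_1,\dots,Y_k]$ with the following properties. If $n\in H$, then $G(n,Y)$ has a zero in $\Pi^k$. If $n\in\mathbb N\setminus H$, then $G(n,Y)$ has no zero in $\cO^k$.
\end{lemma}

\begin{proof}
Let $H$ be computably enumerable and noncomputable. By DPRM and the quadratic case of (R3), there is $G_0\in\cO[N,Z_1,\dots,Z_m]$ such that $n\in H$ if and only if $G_0(n,Z)$ has a zero in $\cO^m$. (Two equations $U=V=0$ combine into $U^2-2V^2=0$.)

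Let $\Theta=\sum_{i=1}^{12}e_iY_{2i-1}Y_{2i}$, where each of $1,-1,\omega,-\omega$ occurs three times among the $e_i$. By (R4), $\Theta(\Pi^{24})\supset12\cO$. Take $m$ disjoint blocks $Y^{(1)},\dots,Y^{(m)}$ of $24$ variables, and put
\[
G=\prod_{\rho}G_0\bigl(N,\ \rho_1+\Theta(Y^{(1)}),\ \dots,\ \rho_m+\Theta(Y^{(m)})\bigr),
\]
where $\rho$ runs over representatives of $(\cO/12\cO)^m$.
\end{proof}

Fix $H$, $G$ and $k$.

\subsection{Preparing the constant field}
Let $E$ be the curve $y^2=x^3+1$, and let $E^b$ be its twist $by^2=x^3+1$. The ring $\cO$ acts on all these curves by $\omega(x,y)=(\omega x,y)$. For $0\ne\alpha\in\cO$ there is a nonconstant $X_\alpha\in F(T)$, independent of $b$, with
\[
x(\alpha Q)=X_\alpha(x(Q)).
\]
If $Q$ is non-torsion, so is $\alpha Q$.

It suffices to prove undecidability over a finite extension of $K$, since equations over it can be expanded in a basis, at the cost of finitely many new coefficients. So we may enlarge $C$ by a finite extension, and $K$ accordingly.

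\begin{lemma}\label{prep}
After such an enlargement, the following hold.
\begin{enumerate}
\item[(a)] $F\subset C$, and $K=C(B)$ for a smooth projective geometrically connected curve $B$ with a $C$-point.
\item[(b)] $E^b(K)=E^b(C)$ for every nonsquare $b\in C$.
\item[(c)] There are nonsquares $b_0,\dots,b_k\in C$ and a set $\cA\subset C^\times$, Diophantine in $K$, with two properties. First, $F^\times\subset\cA\cdot C^{\times2}$. Second, for all $a_1,\dots,a_k\in\cA$ there is an $i$ such that none of $a_1b_i,\dots,a_kb_i$ is a square in $C$.
\item[(d)] Each $E^{b_i}(C)$ contains a non-torsion point $P_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Arrange (a), and arrange that all geometric homomorphisms from the Jacobian $J$ of $B$ to $E$ are defined over $C$. These conditions persist under further finite extensions.

They imply (b). Indeed, a point of $E^b(K)$ induces a $C$-homomorphism $J\to E^b$. Its composite with the isomorphism $E^b\to E$, $(x,y)\mapsto(x,y\sqrt b)$, changes sign under $\sqrt b\mapsto-\sqrt b$. But the composite is defined over $C$, so it is zero and the point is constant.

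If $C^\times/C^{\times2}$ is infinite, choose $b_0,\dots,b_k$ in distinct nontrivial square classes. Call this Case I.

Otherwise, adjoin the square roots of all elements of $C$. This is a finite extension, in which every element of $F$ is a square. By hypothesis, a Sylow $2$-subgroup of the original absolute Galois group has order at least $4$, so it is infinite by the Artin--Schreier theorem. The current field therefore has a finite Galois extension of even degree. Replace $C$ by the fixed field of an involution of that extension. Now $C$ contains a nonsquare $b$, and we put $b_0=\dots=b_k=b$. Call this Case II.

For (d), take an integer $y_0\ge1$. The equation $x^3+1=b_iy_0^2$ has a root $x_0$ in an extension of degree $1$ or $3$. If $b_i$ is transcendental over $\Q$, the point $(x_0,y_0\sqrt{b_i})$ of $E$ is not torsion. If $b_i$ is algebraic, these points have bounded degree over $\Q$ as $y_0$ varies, so only finitely many are torsion, by Northcott's theorem. Thus (d) holds after an extension of odd degree, and such an extension keeps nonsquares nonsquare.

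Finally we define $\cA$. In Case II take $\cA=\{1\}$. In Case I take the nonzero elements of $\Phi(K)+\omega\,\Phi(K)$, with $\Phi$ from Theorem \ref{C}, so that $F^\times\subset\cA\subset C^\times$. For each $j$, at most one of the $k+1$ products $a_jb_i$ is a square. This proves (c).
\end{proof}

\begin{lemma}\label{indices}
There is $u\in K\setminus C$ with $[K:C(u)]$ odd such that $\mathcal X=\{X_\alpha(u):0\neq\alpha\in\cO\}$ is Diophantine in $K$.
\end{lemma}

\begin{proof}
By (a), $B$ has a divisor of odd degree at least $2g+3$, where $g$ is the genus. By Riemann--Roch, the members of its complete linear system that contain a triple point form a closed subset of codimension at least $2$. A general pencil over $C$ avoids this subset and has no base point. It gives a map $h\colon B\to\mathbb P^1$ of odd degree with ramification indices at most $2$. After composing with a suitable M\"obius transformation, $h$ satisfies the hypotheses of (R5) for $f=T^3+1$.

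We obtain $u$ of odd degree such that $\cE:(u^3+1)y^2=x^3+1$ satisfies $\cE(K)=\cE(C(u))$. The points of $\cE(C(u))$ correspond to the $C$-morphisms $E\to E$ commuting with $-1$, that is, to endomorphisms translated by $2$-torsion points. So $\cE(K)=\cO U\oplus\cE[2]$ with $U=(u,1)$. Hence
\[
\cO U=\bigcup_{\rho\in\{0,1,\omega,1+\omega\}}\bigl(\rho U+2\cE(K)\bigr)
\]
is Diophantine, and $\mathcal X$ is the set of abscissas of its nonzero points.
\end{proof}

\subsection{A norm equation that evaluates endomorphisms}
For $c\in C^\times$, $\xi\in K$ and $Q,Q'\in E^b(K)$, define
\[
\mathsf N(c,\xi;Q,Q'):\quad Q\neq O\ \wedge\ Q'\neq O\ \wedge\ \exists s_1,s_2\ \ \bigl(\xi-x(Q')\bigr)\bigl(u-x(Q)\bigr)=s_1^2-cs_2^2 .
\]

\begin{lemma}\label{sound}
Let $b\in C^\times$, let $c\in C$ be a nonsquare, and let $0\neq\alpha\in\cO$. Let $Q,Q'\in E^b(C)$ with $Q$ non-torsion. If $\mathsf N(c,X_\alpha(u);Q,Q')$ holds in $K$, then $Q'=\pm\alpha Q$.
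\end{lemma}

\begin{proof}
Since $[K:C(u)]$ is odd, some place $v$ of $K$ above $u=x(Q)$ has odd ramification index and odd residue degree. Then $c$ is a nonsquare in the residue field, so every nonzero value of $s_1^2-cs_2^2$ has even order at $v$.

It follows that the nonzero function $X_\alpha(T)-x(Q')$ has odd order at $T=x(Q)$. It has no pole there, because $\alpha Q\neq O$. So it vanishes there, which means $x(\alpha Q)=x(Q')$.
\end{proof}

\begin{lemma}\label{complete}
For each $\pi\in\Pi$ there is $a_\pi\in F^\times$ such that $\mathsf N(a_\pi b,X_\pi(u);Q,\pi Q)$ holds in $K$ for every $b\in C^\times$ and every non-torsion $Q\in E^b(C)$.
\end{lemma}

\begin{proof}
Let $p$ be the norm of $\pi$, and write $\chi_c(\sigma)=\sigma(\sqrt c)/\sqrt c$. The group $E[\pi]$ is cyclic of order $p$, and $\mathrm{Gal}(\overline F/F)$ acts on it by a character $\rho$ with values in $\mathbb F_p^\times$. Choose $a_\pi\in F^\times$ with
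\[
\Bigl(\frac{\rho(\sigma)}p\Bigr)=\chi_{a_\pi}(\sigma).
\]
Put $c=a_\pi b$. An element $\sigma\in\mathrm{Gal}(\overline C/C)$ acts on $E^b[\pi]$ as multiplication by $\chi_b(\sigma)\rho(\sigma)$. Since $p\equiv3\pmod4$, the Legendre symbol of this multiplier is $\chi_c(\sigma)$.

Let $S$ generate $E^b[\pi]$, and put
\[
h_\pm(T)=\prod_{\nu\in\mathbb F_p^\times,\ (\frac\nu p)=\pm1}\bigl(T-x(Q+\nu S)\bigr).
\]
Since $\sigma$ fixes $Q$, it fixes both $h_+$ and $h_-$ if $\chi_c(\sigma)=1$, and swaps them otherwise. Thus
\begin{equation}\label{norm}
h_+h_-=\Bigl(\frac{h_++h_-}2\Bigr)^2-c\,\Bigl(\frac{h_+-h_-}{2\sqrt c}\Bigr)^2,
\end{equation}
and both expressions in parentheses lie in $C[T]$.

The function $X_\pi$ has degree $p$. Its finite poles are double, and they are the roots of
\[
\psi(T)=\prod_{\nu=1}^{(p-1)/2}\bigl(T-x(\nu S)\bigr)\in F[T].
\]
Its leading term at infinity is $T/\pi^2$, because $\pi$ multiplies $dx/y$ by $\pi$. The $p$ values $x(Q+\nu S)$, $\nu\in\mathbb F_p$, are distinct because $Q$ is non-torsion, and $X_\pi$ equals $x(\pi Q)$ at each of them. Therefore
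\[
\bigl(X_\pi(T)-x(\pi Q)\bigr)\bigl(T-x(Q)\bigr)=h_+(T)\,h_-(T)\left(\frac{T-x(Q)}{\pi\,\psi(T)}\right)^2 .
\]
Substitute $T=u$ and apply \eqref{norm}.
\end{proof}

\subsection{The reduction}
Write $G(n,Y)=\sum_\mu\gamma_\mu(n)\,\mu$, where $\mu$ runs over all monomials in $Y_1,\dots,Y_k$ of degree at most $e$, for a fixed $e\ge1$. For $n\in\mathbb N$ we define a system $\Sigma_n$. Its unknowns are
\[
\xi_j\in\mathcal X,\quad a_j\in\cA\quad(1\le j\le k),\qquad Q_{i,\mu}\in E^{b_i}(K)\quad(0\le i\le k,\ \deg\mu\le e).
\]
Its conditions, for all $i$, all $j$ and all $\mu$ of degree less than $e$, are
\begin{gather}
Q_{i,1}=P_i,\qquad \sum_{\deg\mu'\le e}\gamma_{\mu'}(n)\,Q_{i,\mu'}=O,\label{s1}\\
\mathsf N\bigl(a_jb_i,\ \xi_j;\ Q_{i,\mu},\ Q_{i,Y_j\mu}\bigr),\label{s2}\\
\mathsf N\bigl(a_jb_i,\ \xi_j;\ Q_{i,\mu}+P_i,\ Q_{i,Y_j\mu}+Q_{i,Y_j}\bigr).\label{s3}
\end{gather}
Solvability of $\Sigma_n$ is expressed by a positive existential sentence computable from $n$. Its coefficients lie in the fixed ring generated by $u$, $\omega$, the $b_i$ and the coordinates of the $P_i$. Such a sentence is effectively a finite disjunction of polynomial systems. So Theorem \ref{B} follows once we show that $\Sigma_n$ is solvable in $K$ if and only if $n\in H$.

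\emph{Suppose $n\in H$.} Take $\boldsymbol\pi=(\pi_1,\dots,\pi_k)\in\Pi^k$ with $G(n,\boldsymbol\pi)=0$. Put
\[
\xi_j=X_{\pi_j}(u),\qquad Q_{i,\mu}=\mu(\boldsymbol\pi)P_i,
\]
and use Lemma \ref{prep}(c) to choose $a_j\in\cA\cap a_{\pi_j}C^{\times2}$. Then \eqref{s1} holds. Each $\mu(\boldsymbol\pi)$ is either $1$ or a nonzero nonunit, so it is neither $0$ nor $-1$. Hence $Q_{i,\mu}$ and $Q_{i,\mu}+P_i$ are non-torsion. In both \eqref{s2} and \eqref{s3} the second point is $\pi_j$ times the first, so both conditions hold by Lemma \ref{complete}.

\emph{Suppose $\Sigma_n$ has a solution.} Write $\xi_j=X_{\alpha_j}(u)$ with $0\ne\alpha_j\in\cO$. By Lemma \ref{prep}(c), there is an $i$ such that every $a_jb_i$ is a nonsquare in $C$. Fix this $i$ and drop it from the notation. By Lemma \ref{prep}(b), all the points $Q_\mu$ are constant, so Lemma \ref{sound} applies to them.

Condition \eqref{s2} with $\mu=1$ gives $Q_{Y_j}=\beta_jP$, where $\beta_j=\pm\alpha_j$. We show by induction on the degree that $Q_\mu=\mu(\boldsymbol\beta)P$ for all $\mu$.

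Assume this for some $\mu$ of degree less than $e$. Then $Q_\mu$ is non-torsion, so \eqref{s2} gives $Q_{Y_j\mu}=\pm\beta_jQ_\mu$. The point $Q_\mu+P$ lies in $\cO P$ and is nonzero by \eqref{s3}, so it too is non-torsion. If the sign were negative, \eqref{s3} would give
\[
\beta_j(P-Q_\mu)=\pm\beta_j(P+Q_\mu).
\]
Then $2\beta_jQ_\mu=O$ or $2\beta_jP=O$, which is impossible. So $Q_{Y_j\mu}=\beta_jQ_\mu$, completing the induction.

Now \eqref{s1} reads $G(n,\boldsymbol\beta)P=O$. Since $P$ is non-torsion, $G(n,\boldsymbol\beta)=0$, and Lemma \ref{poly} gives $n\in H$. This proves Theorem \ref{B}. \qed

\end{document}
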